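# Streaming $(1+\varepsilon)$-approximate edit distance pattern matching in sublinear space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a streaming algorithm that reads a pattern of length $m$ followed by a text. After each text symbol it approximates, within a factor $1+o(1)$, the smallest edit distance between the pattern and a suffix of the text. Its space and its time per symbol are $m^{2/3+o(1)}$, up to factors polylogarithmic in the text length. It needs no bound on the distance. Earlier algorithms, such as the $\widetilde O(k^2)$-space algorithm of Bhattacharya and Koucký, compute distances exactly up to a threshold $k$, and save no space when the distance is large. Our main step shows that distances of at least $k$ can be approximated from $m^{1+o(1)}/k$ pattern symbols chosen in advance. We also obtain a sketch of $n^{2/3+o(1)}$ bits that approximates the edit distance of two strings of length at most $n$ within a factor $1+o(1)$.

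## 1 Introduction

In streaming pattern matching, a pattern $P$ of length $m$ and then a text $T$ arrive one symbol at a time, and there is no room to keep either. Porat and Porat [PP09] showed that exact occurrences can still be found in polylogarithmic space. For occurrences with at most $k$ mismatches, Clifford, Kociumaka and Porat [CKP19] reached space $\widetilde O(k)$.

Edit distance has proved harder. Let $\Delta(b)$ be the smallest edit distance between $P$ and a suffix of the first $b$ symbols of $T$. The $k$-edit problem asks for $\Delta(b)$ whenever it is at most $k$. Starikovskaya [Sta17] solved it in space $\widetilde O(k^8\sqrt m)$. Kociumaka, Porat and Starikovskaya [KPS21] lowered this to $\widetilde O(k^5)$, and Bhattacharya and Koucký [BK23] to $\widetilde O(k^2)$, with the same bound on the time per symbol.

Exact answers require $\Omega(k)$ bits, so this line of work cannot handle all distances in sublinear space. For Hamming distance, approximation removes the obstacle: Clifford and Starikovskaya [CS16] obtained a factor $1+\varepsilon$ in space about $\sqrt m$. For edit distance we know of no earlier streaming algorithm that achieves even a constant factor in space $o(m)$.

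We give such an algorithm, with a factor tending to one. Below, $n$ bounds the total length of the input, and $m$ and $n$ are known in advance.

**Theorem 1.1.** *There is a randomized streaming algorithm that, after the $b$-th text symbol, outputs $\widetilde\Delta(b)$ with*
$$\Delta(b)\le\widetilde\Delta(b)\le\Big(1+\frac1{\log\log m}\Big)\Delta(b).$$
*With probability at least $1-1/n$ this holds for all $b$. The space and the time per symbol are $m^{2/3+o(1)}\operatorname{polylog}n$.*

The theorem combines [BK23] with an algorithm that becomes cheaper as the threshold grows.

**Theorem 1.2.** *For $1\le k\le m$, the same statement holds with the guarantee*
$$\Delta(b)\le\widetilde\Delta(b)\le\Delta(b)+\frac{\max(k,\Delta(b))}{\log\log m}$$
*and with space and time per symbol $(m/k)\,m^{o(1)}\operatorname{polylog}n$. The algorithm inspects only that many positions of the pattern, and it selects them before seeing the input.*

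Up to the lower-order factors, the number of inspected positions is optimal, since detecting $2k$ random substitutions takes $\Omega(m/k)$ probes. For $k\ge m^{1/2+\Omega(1)}$ the space is polynomially below the lower bound for exact answers.

Koucký and Saks [KS24] point out that little is known about sketches that only approximate edit distance. Our method gives a sketch of truly sublinear size.

**Theorem 1.3.** *There is a public-coin sketch of $n^{2/3+o(1)}$ bits for strings of length at most $n$ such that the sketches of $x$ and $y$ yield $\operatorname{ED}(x,y)$ within a factor $1+1/\log\log n$, with probability at least $2/3$. If the decoder holds $y$, a sketch of $x$ with $n^{1/2+o(1)}$ bits suffices.*

These results are asymptotic. The $o(1)$ in the exponents is $O(\log\log\log m/\sqrt{\log\log m})$. We do not claim that the exponents $2/3$ and $1/2$ are optimal, and we do not improve the bounds for the exact problem.

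Our starting point is OpenAI's almost-linear time approximation scheme for edit distance [OAI26]. From it we take the following ideas:

- improving coarse estimates in passes;
- averaging dynamic programming tables to obtain cost proxies;
- a telescoping variance bound that confines most of an alignment to narrow bands;
- online prediction within a band, and comparison of nearby alternatives on a shared sample;
- clipping estimates at the true cost in the analysis.

That scheme works on stored strings and makes roughly one recursive call per child of each node it visits. We can afford only a vanishing fraction of the children, drawn independently of the text. The resulting noise is far larger than the error a level of the recursion may contribute. Our main technical contribution is a refinement step that tolerates this noise and runs in one pass over the text. We prove everything we need about it here.

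### 1.1 Related work

Chakraborty, Das and Koucký [CDK19] gave an online algorithm with a constant factor and additive error $m^{8/9}$. It uses working space $O(m^{1-1/54})$ on top of a stored pattern. For two strings, space about $\sqrt n$ suffices for a $(1+\varepsilon)$-approximation when one of them is available for random access [CFH+21].

The embedding of Ostrovsky and Rabani [OR07] gives short sketches with approximation factor $2^{O(\sqrt{\log n\log\log n})}$. Koucký and Saks [KS24] built exact sketches of size $k\,n^{o(1)}$ for distances up to $k$.

Andoni, Krauthgamer and Onak [AKO10] introduced the model in which one string is sampled and the other is known, and obtained polylogarithmic approximations in it. Section 3 adapts their tree distance and precision sampling. The use of an alignment's regularity across scales to get a factor $1+\varepsilon$ is due to Mao and Rubinstein [MR26]. Our prediction rule is the optimistic rule of Rakhlin and Sridharan [RS13]. The device in Section 9 of sampling both strings to cover all shifts goes back to Batu et al. [BEK+03].

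## 2 Notations and preliminaries

We write $x(a,b]$ for $x_{a+1}\cdots x_b$, and $\operatorname{ED}$ for edit distance. Logarithms are binary, and $\ln$ is the natural logarithm. A symbol has $O(\log n)$ bits.

Until Section 8 we assume only that $|P|\le m$, that $|T|\le 3m$, and that $m$ exceeds a sufficiently large constant. Smaller patterns can be handled by exact dynamic programming.

### 2.1 The tree of the pattern

Let $\ell=\lceil\log\log m\rceil$ and $H=2^\ell$, so that $H=\Theta(\log m)$. Set
$$M=2^{\lceil\sqrt\ell\rceil},\quad B=M^\ell,\quad K=2^{\ell^2},\quad G=2^{\lceil\ell/2\rceil},\quad S=\lceil H/\ell^6\rceil,\quad \delta=H^{-2},$$
$$\theta=M^{-5},\quad\zeta=\ell^{-9},\quad\eta=\ell^{10},\quad\tau=\frac{\zeta}{2\eta},\quad\Lambda=\ell^{23},\quad Q=\frac{3\Lambda}{\zeta}.$$
We use freely that $\ell^{O(1)}\ll M$, $M^{O(1)}\ll G$, $(BH)^{O(1)}\ll K$ and $K^{O(M)}=m^{o(1)}$. An event holds *with high probability* if it fails with probability $e^{-\Omega(H^2)}$.

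Split $(0,|P|]$ recursively into $M$ intervals of nearly equal length, stopping at length at most one. The resulting tree has height $J=O(H/\sqrt\ell)$. A node $v=(l_v,r_v]$ has length $|v|$ and substring $P_v$. The *block* of $v$ is its subtree cut off $\ell$ levels below $v$.

Define
$$c(v,a,b)=\operatorname{ED}(P_v,T(a,b]),\qquad z(v,a,b)=b-a-|v|.$$
Then $c\ge|z|$, and moving $a$ or $b$ by one changes $c$ by at most one. The following inequality also appears in [OAI26].

**Proposition 2.1.** *Let $v_1,\dots,v_M$ be the children of $v$, and let $a\le a_i\le b_i\le b$. Put $b_0=a$ and $a_{M+1}=b$. Then*
$$c(v,a,b)\le\sum_{i=1}^M c(v_i,a_i,b_i)+\sum_{i=0}^M|a_{i+1}-b_i|.$$

*Proof.* The function $f_j(p)=\operatorname{ED}(P_{v_1}\cdots P_{v_j},T(a,p])$ is $1$-Lipschitz on $[a,b]$. Also $f_0(a)=0$ and $f_j(b_j)\le f_{j-1}(a_j)+c(v_j,a_j,b_j)$. Apply induction on $j$. ∎

### 2.2 Online prediction

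Let $O_1,\dots,O_M$ be finite sets of *options*, with weights $w_i>0$. Fix a family of *plans* in $O_1\times\dots\times O_M$ such that every option occurs in some plan. Let $\mathcal X$ be the set of tuples $x=(x_1,\dots,x_M)$ of marginals of distributions on plans, and put
$$\Psi(x)=\frac1\eta\sum_i w_i\sum_{e\in O_i}x_i(e)\ln x_i(e).$$

In round $t$ we receive a *hint* $h^t$, which assigns a number to every option. We choose the $x^t\in\mathcal X$ minimizing $\langle C^{t-1}+h^t,x\rangle+\Psi(x)$. We then receive a vector $d^t\ge0$ and put $C^t=C^{t-1}+h^t-d^t$, where $C^0=0$.

**Proposition 2.2.** *Suppose that, for all $t$ and $i$, the entries of $d^t$ on $O_i$ differ by at most $\zeta w_i/\eta$. Then for every plan $(e_1,\dots,e_M)$,*
$$\sum_{t=1}^S\langle h^t-(1+\zeta)d^t,x^t\rangle\le\sum_{t=1}^S\sum_i(h^t-d^t)(e_i)+\frac1\eta\sum_iw_i\ln|O_i|.$$

*Proof.* Let $\Phi(C)=\min_{x\in\mathcal X}\big(\langle C,x\rangle+\Psi(x)\big)$. By the choice of $x^t$,
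$$\Phi(C^{t-1}+h^t)\ge\Phi(C^{t-1})+\langle h^t,x^t\rangle.$$
The marginals $x^t_i$ have full support. First-order optimality gives, for all $y\in\mathcal X$,
$$\langle C^t,y\rangle+\Psi(y)\ge\Phi(C^{t-1}+h^t)+\sum_i\Big(\frac{w_i}\eta\mathrm{KL}(y_i\|x_i^t)-\langle d_i^t,y_i\rangle\Big).$$
By the Gibbs variational inequality, the $i$-th summand is at least $-\frac{w_i}{\eta}\ln\langle x_i^t,\exp(\eta d_i^t/w_i)\rangle$. Take out the smallest entry of $d^t_i$ and use $e^u\le1+(1+\zeta)u$ for $0\le u\le\zeta$. The summand is then at least $-(1+\zeta)\langle d_i^t,x_i^t\rangle$. Hence
$$\Phi(C^t)-\Phi(C^{t-1})\ge\langle h^t-(1+\zeta)d^t,x^t\rangle.$$
Sum over $t$. Finally, $\Phi(C^S)\le\sum_iC^S(e_i)$ and $\Phi(0)\ge-\frac1\eta\sum_iw_i\ln|O_i|$. ∎

### 2.3 Algorithms for small distances

**Proposition 2.3 ([BK23]).** *There is a randomized streaming algorithm that reports $\Delta(b)$ whenever $\Delta(b)<k$, and otherwise reports that $\Delta(b)\ge k$. Its space and time per symbol are $k^2\operatorname{polylog}n$, and its error probability can be made any inverse polynomial in $n$.*

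**Proposition 2.4 ([KS24]).** *There is a public-coin sketch of size $k\,2^{O(\sqrt{\log n\log\log n})}$ for strings of length at most $n$. With probability at least $1-1/n$, two sketches yield the edit distance if it is at most $k$, and otherwise reveal that it exceeds $k$.*

## 3 Coarse approximation algorithm

A *scale* at a node $v$ is a power of two $\beta\ge K^{-\operatorname{depth}(v)}$. The *$\beta$-grid* consists of the nonnegative multiples of $\max(1,\beta/K)$. Rounding a position $b$ down to this grid gives $\lfloor b\rfloor_\beta$ and moves it by at most $\beta/K$.

An *item* is a tuple $q=(v,\beta,a,b)$, where $a\le b\le|T|$ lie on the $\beta$-grid and $|z(v,a,b)|\le\beta$. We write $c(q)$, $z(q)$ and $\beta(q)$ for its cost, length difference and scale.

A *test of quality $A$* declares some items *certified*, subject to two conditions:

- every certified item has $c(q)\le\beta(q)$;
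- every item with $c(q)\le\beta(q)/A$ is certified.

We need two auxiliary quantities:
$$d(v,b)=\min_a c(v,a,b),\qquad f(v,b)=\operatorname{ED}(P_v,T(b-|v|,b]).$$
In the definition of $f$, the text is extended to the left by dummy symbols. The function $d$ is $1$-Lipschitz in $b$, the function $f$ is $2$-Lipschitz, and $f\le2d$.

A pair $(v,\beta)$, and every item on it, is *trivial* if $|v|\le\beta/K$. It is *terminal* if it is trivial or $v$ is a leaf. There are $2^{O(H)}$ nontrivial items. Terminal pairs come with *terminal values* $c^\dagger(q)$ and $Z_\beta(v,b)$ satisfying
$$c\le c^\dagger\le c+O(\ell^{-2})\max(c,\beta),\qquad f\le Z_\beta\le4d+\delta\beta.\tag{1}$$
For trivial pairs we take $c^\dagger=\max(|v|,b-a)$ and $Z_\beta=|v|$, which require no access to the strings. For the other terminal pairs we compute $c$ and $f$ exactly. In every test, a terminal item is certified exactly when $c^\dagger\le\beta$. This is consistent with any quality $A\ge2$.

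We now extend $Z_\beta(v,b)$ to nonterminal pairs, for $b$ on the $\beta$-grid. Let $v_1,v_2,\dots$ be the at most $B$ leaves of the block of $v$, and let $o_i=r_v-r_{v_i}$. Let $\rho$ range over the powers of two from $\rho_0=\delta\beta/(8B)$ to $\beta/2$, and put
$$L_\rho(u)=\min(\rho,\max(0,u-\rho)).$$
Define
$$s_{i,\rho}=\min_{b'}\big\{Z_{2\rho}(v_i,b')+2|b'-(b-o_i)|\big\},$$
where $b'\le b$ lies on the $2\rho$-grid within distance $2\rho$ of $b-o_i$. An empty minimum is $\infty$.

For each $i$ draw a *coin* $u_i$ uniformly from $\{1/K,2/K,\dots,1\}$. It is shared by all entries at $v$. With $\pi_\rho=\min(1,H^7\rho/\beta)$, set
$$\widehat Y=\sum_{i,\rho:\;u_i\le\pi_\rho}\frac{L_\rho(s_{i,\rho})}{\pi_\rho},\qquad Z_\beta(v,b)=B\rho_0+\frac{\widehat Y+\delta\beta/8}{1-\delta}.$$
Certify a nonterminal item $(v,\beta,a,b)$ if $Z_\beta(v,b)+|z|<\beta$.

**Proposition 3.1.** *With high probability this is a test of quality $A_0=8BH$.*

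*Proof.* Let $Y=\sum_{i,\rho}L_\rho(s_{i,\rho})$, and condition on the coins of lower nodes. Then $\widehat Y$ has mean $Y$. Apart from deterministic terms, it is a sum over $i$ of independent variables in $[0,\ell^2\beta/H^7]$. By Bernstein's inequality and a union bound, with high probability $|\widehat Y-Y|\le\delta Y+\delta\beta/8$ for all entries. In that case
$$B\rho_0+Y\le Z_\beta(v,b)\le(1+3\delta)Y+\delta\beta.$$

Let $C_0=4$ and $C_h=(1+16\delta)(C_{h-1}+2B)$, so that $C_h\le3BH$ for $h\le H$. We prove by induction on the height $h$ of $v$ that
$$\min(f(v,b),\beta)\le Z_\beta(v,b)\le C_h\,d(v,b)+\delta\beta.$$
For terminal pairs this follows from (1).

For the lower bound, let $f_i=f(v_i,b-o_i)$. By induction $s_{i,\rho}\ge\min(f_i,2\rho)$, so $\rho_0+\sum_\rho L_\rho(s_{i,\rho})\ge\min(f_i,\beta)$. Sum over $i$ and use $\sum_if_i\ge f(v,b)$.

For the upper bound, take an alignment of cost $d=d(v,b)$. Suppose it spends $d_i$ on $v_i$ and ends that piece at text position $b_i$. Then $|b_i-(b-o_i)|\le d$. Put $y_i=C_{h-1}d_i+2d$.

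- If $\rho<d$, then $L_\rho(y_i)=\rho$, which is the largest possible value.
- If $\rho\ge d$, the choice $b'=\lfloor b_i\rfloor_{2\rho}$ gives $s_{i,\rho}\le y_i+3\delta\rho$. In particular $L_\rho(s_{i,\rho})=0$ once $\rho\ge2y_i$.

Thus $\sum_\rho L_\rho(s_{i,\rho})\le(1+12\delta)y_i$, and $Y\le(1+12\delta)(C_{h-1}+2B)d$. This completes the induction.

A certified item therefore has $c\le f+|z|<\beta$. An item with $c\le\beta/A_0$ has $Z_\beta+|z|\le(3BH+1)c+\delta\beta<\beta$. ∎

## 4 Algorithm overview

We improve the test in *passes*. Each pass halves $A$, and the last one supplies the output.

A pass starts from upper bounds on the costs of the certified items and lowers them in $S$ rounds. Ordinary dynamic programming on the previous round's values would move an improvement up one level per round. This is too slow. Every reference to an earlier round multiplies the size of our sample, so $S$ must be much smaller than $J$.

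Instead, an item uses the earlier rounds to choose a distribution over ways of aligning its children. It then evaluates that choice on the *current* round, by sampling a few children and measuring how much their values have just fallen. An improvement can thus cross many levels at once. Proposition 2.2 shows that choosing from old information loses little, provided that the alternatives for each child fall by nearly equal amounts. We arrange this by restricting the choice to alignments in a narrow band, and by letting each alternative borrow the value of the best one at a small surcharge.

Two difficulties remain. First, a minimum of noisy values is biased downward. We show that the surcharge makes this bias negligible, and we average out the noise once every $\ell$ levels. Second, the optimal alignment sometimes leaves the band. There we use ordinary dynamic programming and lose one round. The total weight of such places turns out to be small.

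## 5 Description of the algorithm

We describe one pass, given a test of quality $A$ with $2\le A\le A_0$. All tables of the pass are defined on certified items only.

*Actions.* Let $q=(v,\beta,a,b)$ be nonterminal. An *action* of $q$ is a list $\alpha$ of certified items $q_i=(v_i,\beta_i,a_i,b_i)$, one for each child of $v$, such that:

- $\beta/K\le\beta_i\le\beta$;
- $a_i$ and $b_i$ lie in $[a,b]$ and on the $\beta$-grid;
- $a_i-l_{v_i}$ and $b_i-r_{v_i}$ are within $2\beta$ of $a-l_v$.

There are at most $K^3/2$ candidates for each $q_i$. For a table $X$, put
$$X(\alpha)=\sum_iX(q_i)+\sum_{i=0}^M|a_{i+1}-b_i|,$$
with the conventions of Proposition 2.1. The action is *connected* if the second sum is zero.

*Proxies.* Let $X_0(q)=\beta(q)$. Let $X_{r+1}(q)=c^\dagger(q)$ for terminal $q$, and otherwise $X_{r+1}(q)=\min(X_r(q),\min_\alpha X_r(\alpha))$. The *proxy* is $\phi=\frac1G\sum_{r=0}^{G-1}X_r$. By Proposition 2.1, each $X_r$ is at least $c$. Averaging the inequalities $X_{r+1}(q)\le X_r(\alpha)$ gives the second part of
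$$\max(c(q),\beta/G)\le\phi(q)\le\beta,\qquad\phi(q)\le\phi(\alpha)+\beta/G\ \text{ for every action }\alpha.\tag{2}$$
For terminal items, $\phi\le c^\dagger+\beta/G$.

*Regular actions.* Write $\phi=\phi(q)$ and $z=z(q)$. A connected action is *regular* if $\phi(\alpha)\le(1+\theta)\phi$ and
$$\Big|\sum_{i\le j}z(q_i)-\frac z\phi\sum_{i\le j}\phi(q_i)\Big|\le\theta\phi\qquad\text{for all }j.$$
A nonterminal item is *open* if it has a regular action, $\beta/G\le\theta\phi$, and $|z|\le(1-1/M)\phi$. For an open item, let $I_i$ be the set of $i$-th entries of its regular actions, and put
$$w_i=\max_{q'\in I_i}\phi(q')+\phi/M^2.$$

**Proposition 5.1.** *For an open item:*

1. *$\sum_iw_i\le2\phi$, and $w_i\le(1+1/\ell)\phi$ for each $i$;*
2. *the costs of any two items of $I_i$ differ by at most $\tau w_i/2$;*
3. *if $q'\in I_i$ and $\phi(q')\ge\phi/M^2$, then $\phi(q')\ge w_i/3$.*

*Proof.* Take regular actions $\alpha,\alpha'$ and an index $j$. Let $\sigma=|b_j-b_j'|$, and let $\omega$ be the absolute difference between the sums of their first $j$ proxies.

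The first $j$ items of one action, followed by the remaining items of the other, form an action. By (2) its $\phi$-value is at least $(1-\theta)\phi$. Each of $\alpha,\alpha'$ has value at most $(1+\theta)\phi$. Comparing these values in both orders gives $\omega\le\sigma+2\theta\phi$. Regularity gives $\sigma\le(1-1/M)\omega+2\theta\phi$. Hence $\sigma\le4M\theta\phi$ and $\omega\le6M\theta\phi$.

It follows that two items of $I_i$ differ by at most $12M\theta\phi\le\phi/M^3$, both in cost and in proxy. All three claims follow, using $w_i\ge\phi/M^2$ and $1/M\le\tau/2$. ∎

*One round.* We define tables $U^0=\phi,U^1,\dots,U^S$, by induction on the height of the node and then on the round. On terminal items they all equal $\phi$.

To define $U^t$ at a node $v$, we work within the block of $v$. An item $\ell-j$ levels below $v$ has *level* $j$. It is a *bottom* item if it is terminal or has level $0$. First compute the dynamic programming values
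$$F^t(q)=\begin{cases}U^{t-1}(q)&\text{for bottom items},\\ \min\big(\phi(q),\min_\alpha F^t(\alpha)\big)&\text{otherwise.}\end{cases}$$

Next run $H^4$ independent *copies* of the following procedure. For each round and each edge of the block, a copy has a coin uniform in $\{1/M^2,2/M^2,\dots,1\}$. Blocks of different nodes have independent coins.

Consider an open item $q$ of level $j\ge1$. An *option* for its $i$-th child is an item $q'\in I_i$ together with a *mode*. Mode *old* is always allowed. Mode *new* is allowed if $\phi(q')\ge\phi(q)/M^2$ and $q'$ is either a bottom item or open. Let $O_i$ be the set of options, so $|O_i|\le K^3$. A *plan* is a regular action with an allowed mode for each entry.

Each option has a *forecast* $\widetilde R^t$ and a *value* $R^t\le\widetilde R^t$:

| Option | Forecast | Value |
|---|---|---|
| mode old | $F^t(q')$ | $F^t(q')$ |
| mode new, bottom item | $U^{t-1}(q')$ | $U^t(q')$ |
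| mode new, other item | $\widetilde R^t(q')$ from (4) | $R^t(q')$ from (4) |

For $e\in O_i$ put
$$V_i^t(e)=\min\Big(R^t(e),\ \tau w_i+\min_{e'\in O_i}R^t(e')\Big).\tag{3}$$
Define $\widetilde V_i^t$ in the same way from the forecasts, and let $D_i^t=\widetilde V_i^t-V_i^t\ge0$. The entries of $D^t_i$ differ by at most $2\tau w_i=\zeta w_i/\eta$.

Let $\kappa_j=(1-2\zeta)^{\ell-j}$. Choose $x^t$ by the rule of Section 2.2, with $h^t=\widetilde V^t$ and $d^t=\kappa_{j-1}D^t$. More precisely, we use a distribution on plans with dyadic probabilities whose marginals are each within $\ell_1$-distance $H^{-2}$ of the exact minimizer. This adds $O(\phi(q)/H)$ to the bound of Proposition 2.2.

Let $\pi_i$ be $\min(1,Qw_i/\phi(q))$ rounded up to a multiple of $M^{-2}$. Let $u_i$ be this round's coin on the edge to the $i$-th child. Set
$$\widetilde R^t(q)=\sum_i\langle x_i^t,\widetilde V_i^t\rangle,\qquad R^t(q)=\widetilde R^t(q)-(1-\zeta)\sum_{i:\;u_i\le\pi_i}\frac{\langle x_i^t,D_i^t\rangle}{\pi_i}.\tag{4}$$
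Forecasts and distributions depend only on earlier rounds. The current round enters only through the sampled children.

Finally, for a nonterminal item $q$ at $v$, let $\overline R^t(q)$ be the average of $R^t(q)$ over the copies, and set
$$U^t(q)=\min\big(U^{t-1}(q),\ F^t(q),\ \overline R^t(q)+\phi(q)/H^2\big).\tag{5}$$
The last term is omitted if $q$ is not open.

*End of a pass.* Repeat the $S$ rounds $H^2$ times independently, and let $W$ be the entrywise minimum of the resulting tables $U^S$.

If $A>2$, we form a new test. Given a nonterminal item $q=(v,\beta,a,b)$, let $q^+=(v,8\beta,\lfloor a\rfloor_{8\beta},\lfloor b\rfloor_{8\beta})$. The new test certifies $q$ if the old test certifies $q^+$ and $W(q^+)+16\beta/K\le\beta$. The next pass uses this test with $A/2$ in place of $A$.

*Answering a query.* Let $W$ come from the pass with $A=2$. After $b$ text symbols, output
$$\widetilde\Delta(b)=\min\big\{W(\mathrm{root},\beta,a,\lfloor b\rfloor_\beta)+\beta/K\big\},$$
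where the minimum is over certified items with $8k\le\beta\le64m$. To estimate $\operatorname{ED}(P,T(0,b])$ instead, allow only $a=0$.

## 6 Correctness of the algorithm

Fix a pass whose test is correct, and one of its repetitions. There are two things to show: the estimates do not fall below the true costs, and they come close to them.

We analyze a *guarded* run, in which the right side of (5) is raised to $c(q)$ whenever it is smaller. In this run $c\le U^t\le U^{t-1}$, and $F^t\ge c$ by Proposition 2.1. We first show that the guard is almost never used.

For a random variable $X$, write $[X]_\lambda=\lambda^{-1}\ln\mathbb Ee^{\lambda X}$. This quantity is nondecreasing in $\lambda>0$, convex in $X$, and additive over independent summands.

**Proposition 6.1.** *With high probability the guarded run coincides with the actual run. In the guarded run, every open item $q$ satisfies*
$$\mathbb EU^t(q)\le\mathbb ER^t(q)+2\phi(q)/H^2,$$
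*where $R^t(q)$ comes from one copy in the block of its own node.*

*Proof.* Fix a block, a copy and a round. Condition on all bottom tables and on the coins of earlier rounds. This fixes the forecasts and the distributions $x^t$. We omit the index $t$, and write $c(e)$ for the cost of the item of an option $e$.

Put $\Lambda_j=\Lambda(1+1/\ell)^{-j}\ge\Lambda/3$ and $\epsilon=K^3e^{-\Lambda\tau/6}$. Let $\epsilon_0=0$ and $\epsilon_j=2(\epsilon_{j-1}+\epsilon)$. Since $\Lambda\tau=\ell^4/2$, we have $\epsilon_\ell\le H^{-3}$. We claim that every open item of level $j\ge1$ satisfies
$$\widetilde R(q)\ge c(q),\qquad[c(q)-R(q)]_{\Lambda_j/\phi(q)}\le\epsilon_j\phi(q).\tag{6}$$
Old options and bottom options have fixed forecasts and values that are at least their costs, so they satisfy these bounds too. We proceed by induction on $j$.

By Proposition 5.1(2), $\widetilde V_i(e)\ge c(e)$ for all $e\in O_i$. Regular actions are connected, so
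$$\widetilde R(q)\ge\sum_i\langle x_i,c\rangle\ge c(q).$$
Also $\widetilde V_i\le2w_i$, because $O_i$ contains an old option and $F\le\phi$.

Let $\mu_i=\Lambda_{j-1}/w_i$. By induction, $[c(e)-R(e)]_{\mu_i}\le\epsilon_{j-1}w_i$ for every $e\in O_i$. By (3) and Proposition 5.1(2),
$$e^{\mu_i(c(e)-V_i(e))}\le e^{\mu_i(c(e)-R(e))}+e^{-\mu_i\tau w_i/2}\sum_{e'\in O_i}e^{\mu_i(c(e')-R(e'))}.$$
Hence $[c(e)-V_i(e)]_{\mu_i}\le(\epsilon_{j-1}+\epsilon)w_i$. By convexity, the variable $N_i=\langle x_i,D_i\rangle\ge0$ satisfies
$$[N_i]_{\mu_i}\le g_i:=\langle x_i,\widetilde V_i-c\rangle+(\epsilon_{j-1}+\epsilon)w_i\le3w_i.$$

Let $\lambda=\Lambda_j/\phi(q)$. Proposition 5.1(1) gives $\lambda\le\mu_i$. Let $N_i'=(1-\zeta)N_i\mathbf 1[u_i\le\pi_i]/\pi_i$. We show that $[N_i']_\lambda\le g_i$.

This is immediate if $\pi_i=1$. Otherwise $\nu=(1-\zeta)\lambda/\pi_i$ is at most $\Lambda/(Qw_i)$, so $\nu\le\mu_i$ and $\nu g_i\le\zeta$. Since $u_i$ is independent of $N_i$,
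$$\mathbb Ee^{\lambda N_i'}\le1+\pi_i(e^{\nu g_i}-1)\le\exp\big((1+\zeta)\pi_i\nu g_i\big)\le e^{\lambda g_i}.$$

The variables $N_i'$ depend on disjoint sets of coins. Therefore
$$[\widetilde R(q)-R(q)]_\lambda\le\sum_ig_i\le\widetilde R(q)-c(q)+\epsilon_j\phi(q),$$
which proves (6).

Now let $q$ be an open item at the top of the block, and let $Y=\overline R(q)+\phi(q)/H^2$. Given the bottom tables, the copies are independent. So (6) yields
$$\mathbb E\exp\big(H^4(c(q)-Y)/\phi(q)\big)\le\exp(H-H^2)\le e^{-H^2/2}.$$
Thus $\Pr[Y<c(q)]\le e^{-H^2/2}$ and $\mathbb E\max(0,c(q)-Y)\le\phi(q)/H^2$. A union bound over items and rounds gives the first claim. The inequality $U^t(q)\le\max(c(q),Y)$ gives the second. ∎

For the upper bound we compare the algorithm with a rounded optimal alignment. Fix an item $q_0$ of scale $\beta_0$ with $c(q_0)\le\beta_0/(2A)$.

Consider a tree of items in which the children of each inner item $q$ form a connected action. Let $\Sigma(q)$ be the sum of their proxies, and put $\operatorname{dev}(q)=|\Sigma(q)-\phi(q)|$. Call an inner item *rough* if $\beta(q)/G>\theta\phi(q)$ or its children do not form a regular action.

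**Proposition 6.2.** *There is such a tree with root $q_0$, whose inner items are nonterminal and whose leaves are terminal, such that:*

1. *the scales of all its items sum to $O(H\beta_0)$;*
2. *the proxies of its leaves sum to at most $c(q_0)+O(\beta_0/\ell^2)$;*
3. *$\sum_q\operatorname{dev}(q)=O(\sqrt H\beta_0)$, and the proxies of the rough items sum to $O(M^{10}\sqrt H\beta_0)$.*

*Proof.* We maintain that an item $r$ levels below $q_0$ has $c\le(1+r/H)\beta/(2A)$. Such an item is certified, because $r\le H$.

Given a nonterminal item of scale $\beta$, cut an optimal alignment at the boundaries of the children, and round the text positions down to the $\beta$-grid. Each piece becomes more expensive by at most $2\beta/K$. Give each child the smallest scale in $[\beta/K,\beta]$ that maintains the invariant. The scale $\beta$ qualifies, since $K\ge4AH$. The children form a connected action, and minimality gives $\beta(q_i)\le4Ac(q_i)+\beta/K$.

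Let $\mathcal S$ be the sum of all scales in the tree. On any antichain, the costs sum to at most $c(q_0)+2M\mathcal S/K$. Hence the scales on an antichain sum to at most $2\beta_0+9AM\mathcal S/K$. Summing over the at most $H+1$ depths gives $\mathcal S=O(H\beta_0)$, which is part 1.

Consequently the leaves have total scale at most $3\beta_0$ and total cost at most $c(q_0)+\beta_0/H$. Together with (1) and $\phi\le c^\dagger+\beta/G$, this gives part 2.

By (2), $\operatorname{dev}(q)\le\Sigma(q)-\phi(q)+2\beta(q)/G$. The terms $\Sigma(q)-\phi(q)$ telescope to at most $3\beta_0$. So $\sum_q\operatorname{dev}(q)=O(\sqrt H\beta_0)$.

For an inner item, write $z_i=z(q_i)$ and $\phi_i=\phi(q_i)$, and define
$$\mathcal E(q)=\sum_i\frac{(z_i-z\phi_i/\Sigma)^2}{\phi_i}=\sum_i\frac{z_i^2}{\phi_i}-\frac{z^2}{\Sigma}.$$
Since $|z|\le\min(\phi,\Sigma)$, replacing $z^2/\Sigma$ by $z^2/\phi$ changes this by at most $\operatorname{dev}(q)$. After the replacement, the sum over $q$ telescopes to at most $\sum_{\text{leaves}}z^2/\phi\le3\beta_0$. Thus $\sum_q\mathcal E(q)=O(\sqrt H\beta_0)$.

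Suppose that $\operatorname{dev}(q)+\mathcal E(q)+\beta(q)/G\le\theta^2\phi(q)/16$. Then $\beta(q)/G\le\theta\phi$ and $\Sigma\le(1+\theta)\phi$. By the Cauchy–Schwarz inequality, for every $j$,
$$\Big|\sum_{i\le j}z_i-\frac z\phi\sum_{i\le j}\phi_i\Big|\le\sqrt{\Sigma\,\mathcal E(q)}+\operatorname{dev}(q)\le\theta\phi.$$
So $q$ is not rough. The rough items therefore have total proxy at most $16\theta^{-2}\cdot O(\sqrt H\beta_0)$. ∎

**Proposition 6.3.** *In the guarded run, $\mathbb EU^S(q_0)\le c(q_0)+O(\beta_0/\ell^2)$.*

*Proof.* For an item $q$ of the tree, let $\mathcal A(q)=\sum_{t=1}^S\mathbb EU^t(q)$. Take an inner item $q$ whose depth below $q_0$ is divisible by $\ell$, and consider the block of its node. We bound $\mathcal A(q)$ by the sum of $\mathcal A$ over the bottom items below $q$, plus certain charges.

Walk down the tree from $q$. Give an item mode new if that mode is allowed and the item is either a bottom item or not rough. For $q$ itself, "allowed" means open. Continue to the children of the non-bottom items of mode new. Every other item reached gets mode old and is called a *stop*. A stop $q'$ is of one of three kinds:

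- its proxy is below $M^{-2}$ times that of its parent;
- it has $|z(q')|>(1-1/M)\phi(q')$;
- it is rough.

Fix a copy. For an item of level $j$ with its mode, put $\mathcal L^t=\kappa_jR^t+(1-\kappa_j)\widetilde R^t$. We treat three cases.

*Non-bottom items of mode new.* The children $e_i$ of such an item $q'$, with their modes, form a plan. The sampled sum in (4) is unbiased, and $\kappa_j(1-\zeta)\ge(1+\zeta)\kappa_{j-1}$. Hence
$$\mathbb E\mathcal L^t(q')\le\mathbb E\big\langle\widetilde V^t-(1+\zeta)\kappa_{j-1}D^t,\ x^t\big\rangle.$$
Since $V\le R$ and $\widetilde V\le\widetilde R$, we have $(\widetilde V^t_i-\kappa_{j-1}D^t_i)(e_i)\le\mathcal L^t(e_i)$. Proposition 2.2 holds for every outcome of the coins. Using $\sum_iw_i\le2\phi(q')$ and $\ln|O_i|\le3\ell^2$, it gives
$$\sum_t\mathbb E\mathcal L^t(q')\le\sum_i\sum_t\mathbb E\mathcal L^t(e_i)+O(\ell^{-8}\phi(q')).$$

*Bottom items of mode new.* Here $\mathcal L^t\le U^t+2\ell\zeta(U^{t-1}-U^t)$. The differences telescope, so
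$$\sum_t\mathbb E\mathcal L^t(q')\le\mathcal A(q')+2\ell^{-8}\phi(q').$$

*Stops.* Here $\mathcal L^t(q')=F^t(q')\le\sum_{q''}U^{t-1}(q'')$, where $q''$ ranges over the bottom items at or below $q'$. Since $U^S\ge c\ge|z|$,
$$\sum_t\mathbb E\mathcal L^t(q')\le\sum_{q''}\big(\mathcal A(q'')+\phi(q'')-|z(q'')|\big).$$
Now $\sum_{q''}|z(q'')|\ge|z(q')|$. Also, $\sum_{q''}\phi(q'')$ exceeds $\phi(q')$ by at most the sum of $\operatorname{dev}$ over the non-bottom items of the block at or below $q'$. So the charge for a stop is $\phi(q')-|z(q')|$ plus this sum of deviations.

At the top of the block, $\kappa_\ell=1$. If $q$ has mode new, Proposition 6.1 gives $\mathcal A(q)\le\sum_t\mathbb E\mathcal L^t(q)+2S\phi(q)/H^2$. If $q$ is a stop, then $U^t(q)\le F^t(q)$ and the third case applies directly.

Add these inequalities over all blocks, and apply Proposition 6.2. Items of mode new and tops of blocks are charged $O(\ell^{-8}H\beta_0)$ in total. Stops of the first two kinds contribute $O(H\beta_0/M)$. Rough stops contribute $O(M^{10}\sqrt H\beta_0)$. Each deviation is charged at most once, for a total of $O(\sqrt H\beta_0)$. Therefore
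$$\mathcal A(q_0)\le S\sum_{\text{leaves}}\phi+O(\ell^{-8}H\beta_0).$$
The tables decrease with $t$, so $\mathbb EU^S(q_0)\le\mathcal A(q_0)/S$. The claim follows from $S\ge H/\ell^6$ and Proposition 6.2(2). ∎

In the guarded run, $U^S(q_0)-c(q_0)$ is nonnegative. By Markov's inequality it is $O(\beta_0/\ell^2)$ with probability at least $1/2$. There are $H^2$ repetitions. So, with high probability, all certified items satisfy
$$W(q)\ge c(q),\qquad\text{and}\qquad W(q)\le c(q)+O(\beta(q)/\ell^2)\ \text{ if }c(q)\le\beta(q)/(2A).\tag{7}$$

We check that the new test has quality $A/2$. We have $|c(q)-c(q^+)|\le16\beta/K$, so a newly certified item has $c(q)\le\beta$. Conversely, suppose $c(q)\le2\beta/A$, where $A\ge4$. Then $c(q^+)\le8\beta/(2A)$, and (7) gives $W(q^+)\le\beta/2+O(\beta/\ell^2)$. So $q$ is certified.

There are $\log A_0\le\ell^2$ passes, and with high probability all of them satisfy (7). In particular $\widetilde\Delta(b)\ge\Delta(b)$. For the other direction, take the smallest scale $\beta\ge8\max(k,\Delta(b))$, and round the endpoints of an optimal suffix down to its grid. The resulting item has cost at most $\Delta(b)+2\beta/K\le\beta/4$. By (7),
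$$\Delta(b)\le\widetilde\Delta(b)\le\Delta(b)+O(\ell^{-2})\max(k,\Delta(b)).\tag{8}$$
The same argument with $a=0$ proves (8) for $\operatorname{ED}(P,T(0,b])$.

## 7 Time complexity of the algorithm

The tables are defined everywhere, but we compute only a small part of them. An entry with right endpoint $b$ depends only on entries with right endpoint at most $b$. It can therefore be computed when the $b$-th text symbol arrives.

A *task* $(X,v,p)$ produces the entries of table $X$ at node $v$ whose scale is at least the *floor* $p$. For the tables $U^t$ and $W$, it produces only the entries with $\phi\ge p$. The *weight* of the task is $|v|/p$. We regard the terminal values as one more table, preceding all others. A task with $p\ge K|v|$ concerns only trivial entries and is dropped. Every remaining task has weight above $1/K$.

Queries are answered by the task $(W,\mathrm{root},k/G)$, by (2). A task obtains its inputs from subtasks of two kinds.

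*Subtasks for earlier tables.* Within a block, scales fall by a factor of at most $K^\ell$, and $\phi\ge\beta/G$. So it suffices to request each earlier table used in the definition, at every node of the block, with floor $p/K^{\ell+1}$. There are $H^{O(1)}$ such tables, and the nodes at each depth are disjoint. The total weight of these subtasks is at most $\Gamma_2=K^{O(\ell)}$ times that of the task. For $U^t$ they suffice to compute $F^t$, all forecasts and distributions, and all values from earlier rounds.

*Subtasks for the same table.* These occur only for $Z$ and $U^t$, at the bottom of the block.

For $Z$, a term is used only if $u_i\le H^7\rho/\beta$. So the node $v_i$ needs the floor $pu_i/H^7$, and $\mathbb E[1/u_i]\le1+\ln K$.

For $U^t$, a child in (4) is used only if $u_i\le\pi_i\le2Qw_i/\phi(q)$. By Proposition 5.1(3), all its options of mode new then have proxy at least $\phi(q)u_i/(6Q)$. So, for each copy, a bottom node needs the floor $p\prod(u/6Q)$, where the product is over the coins on the path to that node. Here $\mathbb E[1/u]\le1+2\ln M$.

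In both cases the expected total weight of these subtasks is at most $\Gamma_1$ times that of the task, where
$$\Gamma_1=\max\big\{H^7(1+\ln K),\ H^4(6Q(1+2\ln M))^\ell\big\}=\ell^{O(\ell)}.$$

**Proposition 7.1.** *The tasks depend only on $|P|$, $k$, $m$ and the coins. Their expected total weight is $(|P|/k)\,m^{O(\log\ell/\sqrt\ell)}$.*

*Proof.* A chain of subtasks has at most $N_1=\lceil J/\ell\rceil$ steps that keep the table. It has at most $N_2=O(\ell^2(G+S))=O(H/\ell^4)$ steps to an earlier table. Steps that keep the table use the coins of distinct nodes, so their expected factors multiply. Relative to the initial weight $G|P|/k$, the expected total weight is at most
$$\sum_{i\le N_1,\ j\le N_2}\binom{i+j}{i}\Gamma_1^i\Gamma_2^j\le(2\Gamma_1)^{N_1+1}(2\Gamma_2)^{N_2+1}=\ell^{O(J+\ell)}\,2^{O(H/\ell)}.$$
Since $J=O(H/\sqrt\ell)$, the bound follows. ∎

Before reading the input we generate the tasks, drawing coins as they are needed. We start over if the weight exceeds twice the bound on its expectation. This at most doubles the error probability. The number of tasks is at most $K$ times their weight, which is $(|P|/k)m^{o(1)}$.

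Only tasks for terminal values at leaves read the pattern, and each reads one symbol. This bounds the number of inspected positions.

When a text symbol arrives, we process every subtask before the tasks that use it. A task produces $K^{O(1)}$ nontrivial entries with a given right endpoint. Each entry depends directly on $K^{O(\ell)}$ others. Computing it involves $K^{O(\ell)}$ minimizations over at most $K^{3M}$ actions or plans. The convex programs of Section 2.2 are strongly convex in the marginals, and the ellipsoid method solves them to the required accuracy in time $K^{O(M)}$.

All arithmetic on table entries can be exact. The multipliers have a common denominator of $m^{o(1)}$ bits, and they are nested to depth $H^{O(1)}$. Thus every entry has $m^{o(1)}$ bits and takes $m^{o(1)}$ time. The time per symbol is $(|P|/k+1)m^{o(1)}$.

## 8 Space complexity of the algorithm

A nontrivial entry at $v$ has $\beta<K|v|$. It therefore looks back at most $(K+1)|v|$ text positions. Each task keeps the outputs of its subtasks over a window of this length. A leaf task keeps the last $K+1$ text symbols.

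At scale $\beta'$, the window contains $O(K^2|v|/\beta'+1)$ grid points, and each is the right endpoint of $O(K)$ items. A task with floor $p$ has $K^{O(1)}$ subtasks, whose floors are at least $p/K^{O(\ell)}$. So it stores $K^{O(\ell)}|v|/p$ entries, together with $m^{o(1)}$ coins. By Proposition 7.1, the total space is $(|P|/k+1)m^{o(1)}$ words.

*Proof of Theorem 1.2.* Since $\Delta(b)\le m$, an optimal suffix has length at most $2m$. Start a new instance of the algorithm every $m$ text symbols, and keep it for $3m$ symbols. All instances share the coins and the stored pattern symbols. The oldest live instance answers each query. Its answer satisfies (8) with high probability, and $O(\ell^{-2})\le1/\log\log m$ for large $m$. Run $O(\log n)$ independent versions and output the median. ∎

*Proof of Theorem 1.1.* Run Proposition 2.3 and Theorem 1.2 with $k=\lceil m^{1/3}\rceil$, each with error probability $1/(2n)$. Output the exact distance when it is reported, and the estimate otherwise. ∎

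## 9 Sketching edit distance

We prove Theorem 1.3, using the parameters for $m=2n$.

If the decoder holds $y$, send $|x|$, the sketch of Proposition 2.4 for $k=\lceil\sqrt n\rceil$, and the symbols that our algorithm inspects in the pattern $x$ for that $k$. The claim follows from (8) with $a=0$.

Now suppose that both strings must be sketched. Proposition 2.4 handles distances up to $n^{2/3}$. For every power of two $k\in[n^{2/3},2n]$, we give a sketch of size $n^{1+o(1)}/\sqrt k$. It yields an upper bound on $\operatorname{ED}(x,y)$, possibly infinite, with error $O(k/\ell^2)$ if the distance is at most $k$. The minimum of these bounds proves the theorem.

Truncate $x$ to a length divisible by $k/H$, and add $k/H$ to the final estimate. Only $O(H)$ such lengths are within $O(k)$ of $|y|$, and the sketch of $y$ treats each of them. So we may assume that $|x|$ is public.

Use $x$ as the pattern and $y$ as the text. The decoder computes the single entry $W(\mathrm{root},8k,0,\lfloor|y|\rfloor_{8k})$ and adds $8k/K$. We make one change: all pairs $(v,\beta)$ with $\beta\le\sqrt k$ are also declared terminal. The analysis uses only property (1) of terminal values, so it remains to supply them.

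Consider a nontrivial terminal entry on which the answer depends.

- Its scale lies in $[\sqrt k/K,\sqrt k]$, because one step lowers a scale by a factor of at most $K$. In particular $|v|>\sqrt k/K^2$, so leaves give only trivial entries.
- Its text endpoints are within $K^2k$ of $l_v$ and $r_v$. Indeed, all scales met are at most $8kA_0^3\le Kk$. On a dependency path, $O(H)$ steps change the offsets of the endpoints, each by $O(Kk)$.

So each node has $K^{O(1)}\sqrt k$ such entries. Let $\mathcal N$ be the set of nodes with $|v|>\sqrt k/K^2$ that have a task for terminal values with floor at most $\sqrt k$. This set is determined by the public coins, and it contains every node with such an entry. By Proposition 7.1,
$$\sum_{v\in\mathcal N}|v|\le\sqrt k\cdot(n/k)\,n^{o(1)}.$$

The sketch of $x$ contains $x_v$ for all $v\in\mathcal N$. Each required terminal value is an estimate of the distance between $x_v$ and a window of $y$ of length at most $|v|+\beta$. We obtain it from the unmodified algorithm with the roles exchanged: the window is the pattern, $x_v$ is the text, and the threshold is $\delta\beta\ge1$. These runs use fresh public coins.

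By (8) and $f\le2d$, with high probability all the resulting values satisfy (1). For the analysis, terminal entries that do not affect the answer may be taken to be exact.

Each window contributes $(|v|/\sqrt k)\,n^{o(1)}$ sampled symbols to the sketch of $y$. Hence each node contributes $|v|\,n^{o(1)}$ symbols. Both sketches therefore have size $n^{1+o(1)}/\sqrt k\le n^{2/3+o(1)}$, and (7) gives the required accuracy. To obtain a symmetric scheme, each string is sketched in both roles. ∎
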